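\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\grad}{\nabla}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\avg}[1]{\frac{1}{|#1|}\int_{#1}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title{Eventual regularization for entropy dissipating reaction-diffusion systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every renormalized solution of an entropy dissipating reaction-diffusion system is bounded after a finite time, and smooth if the equation and the domain are. This holds in every dimension $n$, for all diffusion coefficients and for reactions of arbitrary growth. The same improvement of oscillation argument shows that the singular set has parabolic dimension at most $n$, and examples show that this bound is sharp.
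\end{abstract}

\section{Introduction}
Let $\Omega\subset\R^n$ be a bounded connected Lipschitz domain. We study the following system for the concentrations $u=(u_1,\dots,u_m):\Omega\times[0,\infty)\to[0,\infty)^m$,
\begin{equation}\label{e:equation}
\begin{aligned}
\partial_t u_i-\dv(A_i\grad u_i)&=R_i(u) &&\text{in }\Omega\times(0,\infty),\\
A_i\grad u_i\cdot\nu&=0 &&\text{on }\partial\Omega\times(0,\infty),\\
u(x,0)&=u_0(x).
\end{aligned}
\end{equation}
The matrices $A_i(x,t)$ are measurable, with $A_i y\cdot y\ge\lambda|y|^2$ and $|A_i|\le\lambda^{-1}$ for some $\lambda>0$. The main case is $A_i=d_i\,\mathrm{Id}$ with different constants $d_i>0$. We assume that $R$ is locally Lipschitz in $[0,\infty)^m$ and that, for some real numbers $\mu_i$,
\begin{equation}\label{e:entropycondition}
\sum_i R_i(u)(\log u_i+\mu_i)\le0\qquad\text{for all }u\in(0,\infty)^m.
\end{equation}
In other words, the reactions do not increase the entropy
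\[ h(u)=\sum_i\left(u_i(\log u_i+\mu_i-1)+e^{-\mu_i}\right)\ge 0. \]
This is the case for every reversible chemical reaction with mass action kinetics, and for every detailed or complex balanced network of reactions. We always assume that $\int_\Omega h(u_0)<\infty$.

If $R$ grows at most quadratically, or slightly faster, and $A_i=d_i\,\mathrm{Id}$, there are global classical solutions (see \cite{CGV}, \cite{Souplet}, \cite{FMT}, and the earlier paper \cite{GV}, which also estimates the singular set in the quadratic case). For higher order reactions, classical solutions have been obtained under extra assumptions, such as diffusion coefficients which are close to each other \cite{CDF} or large \cite{CMT}. The results for data close to equilibrium in $L^2$ restrict both the order and the dimension \cite{CC}, \cite{Tang}. See \cite{Pierre} for a survey of the subject.

Without growth conditions, the entropy does not even tell us that $R(u)$ is integrable. Fischer \cite{F15} overcame this difficulty by constructing global \emph{renormalized} solutions. He proved in \cite{F17} that they coincide with a strong solution as long as one exists. For complex balanced networks without boundary equilibria, Fellner and Tang \cite{FT} proved that they converge exponentially to equilibrium in $L^1$. These works leave open whether a renormalized solution is ever regular again once the strong solution is lost, either for large time or in some open set. To our knowledge this was not known for mass action kinetics of general order either.

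We answer both questions by an iteration resembling the method that Silvestre \cite{S} used, building on \cite{CV}, to prove eventual regularity for the slightly supercritical quasi-geostrophic equation. In that method the oscillation is reduced on a sequence of shrinking cylinders. What is gained at one scale keeps the supercritical term under control at the next one, provided that the problem is recentered at every step. In \cite{S} the recentering is done in physical space, along the flow. Here we do it in the space of concentrations. At every step we use a new entropy, which is quadratic around the current approximate value of $u$ and equals $h$ far from it. Thus the large values of $R$ enter only through the sign in \eqref{e:entropycondition}. The iteration can start when a local average of $u$ is bounded at one small scale, and after a waiting time this happens at every point.

We prove the following theorems.

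\begin{thm}\label{t:main}
Let $u$ be a solution of \eqref{e:equation}. There is a time $T_0$ such that
\[ |u(x,t)|\le C,\qquad |u(x,t)-u(y,s)|\le C\left(|x-y|+|t-s|^{1/2}\right)^\gamma \]
for all $x,y\in\overline\Omega$ and $t,s\ge T_0$. Here $\gamma>0$ depends only on $\lambda$ and $\Omega$, and $C$ depends also on $m$, $\mu$, $R$ and $\int_\Omega h(u_0)$. Moreover $\osc_\Omega u_i(\cdot,t)\to0$ as $t\to\infty$.

If $\Omega$ and $R$ are smooth and $A_i=d_i\,\mathrm{Id}$, then $u$ is a classical solution of class $C^\infty$ in $\overline\Omega\times(T_0,\infty)$.
\end{thm}

The \emph{singular set} $\Sigma$ consists of the points of $\overline\Omega\times(0,\infty)$ that have no neighborhood where $u$ is essentially bounded. It is relatively closed. By parabolic dimension we mean Hausdorff dimension for the distance $|x-y|+|t-s|^{1/2}$, so that space-time has dimension $n+2$.

\begin{thm}\label{t:partial}
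For every solution of \eqref{e:equation}, the parabolic dimension of $\Sigma$ is at most $n$. Outside $\Sigma$ the solution is locally H\"older continuous, and it is $C^\infty$ under the smoothness assumptions of Theorem \ref{t:main}.
\end{thm}

\begin{thm}\label{t:example}
Let $n\ge1$, $\eps>0$ and $\Omega=(-1,1)^n$. There is a system of the form \eqref{e:equation}--\eqref{e:entropycondition}, with $m=4$, $A_i=d_i\,\mathrm{Id}$, $R\in C^\infty$ and smooth positive initial data, whose solutions have a nonempty singular set of parabolic dimension at least $n-\eps$.
\end{thm}

So the waiting time in Theorem \ref{t:main} is necessary and the dimension in Theorem \ref{t:partial} cannot be lowered. The nonlinearity in Theorem \ref{t:example} is not of mass action type, and we do not decide whether mass action systems can blow up in finite time.

Theorem \ref{t:main} implies that no global classical solution blows up in infinite time. It also turns the convergence in \cite{FT} into exponential convergence in $L^\infty$, by the inequality $\norm{f}_{L^\infty}\le C\norm{f}_{L^1}^{\gamma/(n+\gamma)}\norm{f}_{C^\gamma}^{n/(n+\gamma)}$.

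Leray's argument for eventual regularity is not available in this generality. It would restart the equation at a time when $\sqrt{u_i}\in H^1$. For $n\ge3$ and reactions of order $k$, this space is supercritical as soon as $k>n/(n-2)$. Our proof uses no existence theorem for strong solutions.

Several other ingredients come from earlier work. The logarithmic cutoff which joins a relative entropy to $h$ is due to Fischer \cite{F17}. The comparison with a linear equation is classical in partial regularity theory \cite{GG}. Braukhoff, Raithel and Zamponi \cite{BRZ} combined it with relative entropies, regularized near $u_i=0$, to prove partial regularity of cross-diffusion systems. They assume that the solution is bounded, which in our setting is the whole problem. The proof of Theorem \ref{t:example} starts from self-similar functions like those in the examples of Pierre and Schmitt \cite{PS} for mass dissipating systems.

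Throughout the paper, \emph{solution} means renormalized solution in the sense of \cite{F15}. That is, $u_i\in L^\infty_{loc}([0,\infty);L^1(\Omega))$, $\sqrt{u_i}\in L^2_{loc}([0,\infty);H^1(\Omega))$, and
\begin{equation}\label{e:renormalized}
\begin{aligned}
\partial_t\xi(u)-\sum_i\dv\big(\partial_i\xi(u)A_i\grad u_i\big)&+\sum_{i,j}\partial_{ij}\xi(u)A_i\grad u_i\cdot\grad u_j\\
&=D\xi(u)\cdot R(u)
\end{aligned}
\end{equation}
for every smooth $\xi:[0,\infty)^m\to\R$ such that $D\xi$ has compact support. Here $\grad u_i=2\sqrt{u_i}\,\grad\sqrt{u_i}$. The equation is understood weakly, with test functions in $C_c^\infty(\overline\Omega\times[0,\infty))$, no boundary flux and initial value $\xi(u_0)$. By \cite{F15}, a solution exists for every $u_0$ of finite entropy. Our results apply to all solutions, no matter how they were constructed.

\section{Preliminaries}
This section contains the notation and the basic estimates. In $\R^m$ we use the norm $|u|=\sum_i|u_i|$. We write
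\[ I=\sum_i|\grad\sqrt{u_i}|^2. \]
All constants may depend on $n$, $m$, $\lambda$, $\mu$, $R$, and on the exponent $q$ introduced below.

\subsection*{The entropy estimate}

\begin{thm}[Fischer \cite{F17}]\label{t:entropy}
If $u$ is a solution of \eqref{e:equation}, then for almost every $t>0$
\[ \int_\Omega h(u(\cdot,t))+4\lambda\int_0^t\int_\Omega I\le\int_\Omega h(u_0). \]
\end{thm}

A proof is included in the appendix. In particular $\int_\Omega|u(\cdot,t)|$ is bounded uniformly in $t$.

We will combine this with the Gagliardo--Nirenberg and Poincar\'e inequalities, in the following form. If $D$ is a bounded connected Lipschitz domain and $f_D$ is the average of $f$ on $D$, then
\begin{equation}\label{e:gn}
\norm{f-f_D}_{L^p(D)}^p\le C\norm{\grad f}_{L^2(D)}^2\norm{f}_{L^2(D)}^{p-2},\qquad 2\le p\le p_*:=2+\frac4n.
\end{equation}
Hence every solution belongs to $L^{1+2/n}(\Omega\times(0,T))$ for all $T$.

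\subsection*{Reflection at the boundary}
Since we allow measurable coefficients, boundary points can be treated as interior points. Suppose that $\Omega$ is given locally by $x_n>\Gamma(x')$, with $\Gamma$ Lipschitz, and let
\[ \Pi(y)=(y',\Gamma(y')+|y_n|). \]
This map is Lipschitz, at most two-to-one, has Jacobian $\pm1$, and has the Lipschitz right inverse $x\mapsto(x',x_n-\Gamma(x'))$. The function $u(\Pi(y),t)$ satisfies \eqref{e:renormalized} in the sense of distributions across $\{y_n=0\}$, with the matrices $(D\Pi)^{-1}(A_i\circ\Pi)(D\Pi)^{-T}$. To see this, given a test function $\varphi(y,t)$, use
\[ \varphi(x',x_n-\Gamma(x'),t)+\varphi(x',\Gamma(x')-x_n,t) \]
in the original equation. It is Lipschitz, and therefore admissible by approximation. The new matrices are elliptic with a constant that depends on $\lambda$ and $\Omega$.

Thus there is $r_\Omega>0$ such that every point of $\overline\Omega$ is, after this reflection if necessary, the center of a ball of radius $r_\Omega$ where the equation holds.

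\subsection*{Scaling}
We denote
\[ Q_r(x_0,t_0)=B_r(x_0)\times(t_0-r^2,t_0],\qquad Q_r=Q_r(0,0). \]
We say that $u\ge0$ is a \emph{$\kappa$-solution} in a cylinder if $u_i\in L^\infty_tL^1_x$ and $\sqrt{u_i}\in L^2_tH^1_x$ there, and \eqref{e:renormalized} holds in the sense of distributions with $\kappa R$ in place of $R$. If $u$ is a $\kappa$-solution in $Q_r(x_0,t_0)$, then $u(x_0+rx,t_0+r^2t)$ is an $r^2\kappa$-solution in $Q_1$, with the same ellipticity constant. We never rescale the values of $u$.

\subsection*{Local energy inequalities}
Fix $q\in(1,1+2/n)$ and put $p=2q$, so that $2<p<p_*$. For $a\in[0,\infty)^m$ we measure the oscillation of $u$ around $a$ by
\[ E(u,a;Q)=\avg{Q}\left(|v|^2+|v|^p\right),\qquad\text{where }v_i=\sqrt{1+u_i}-\sqrt{1+a_i}. \]
The next two propositions are proved in the appendix.

\begin{prop}\label{p:energy}
Let $u$ be a $\kappa$-solution in $Q_1$ and let $a\in[0,M]^m$. Then
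\[ \norm{\grad v}_{L^2(Q_{3/4})}^2+\norm{v}_{L^{p_*}(Q_{3/4})}^2\le C(M)\left(E(u,a;Q_1)+\kappa\right). \]
\end{prop}

\begin{prop}\label{p:log}
There is a continuous function $V:[0,\infty)^m\to[0,\infty)$, with $V(u)\le C(1+|u|)$ and $V(u)\to\infty$ as $|u|\to\infty$, such that every $\kappa$-solution satisfies
\[ \partial_tV(u)\le\dv F+C(I+\kappa),\qquad |F|+|\grad (V(u))|\le C\sqrt I, \]
in the sense of distributions, for some vector field $F$.
\end{prop}

\subsection*{The linear equation}
We use the theorem of De Giorgi, Nash and Moser (see \cite[Chapter III]{LSU}).

\begin{thm}\label{t:dgnm}
Let $H\in L^\infty_tL^2_x\cap L^2_tH^1_x$ be a weak solution of the scalar equation $\partial_tH-\dv(A\grad H)=g$ in $Q_{1/2}$, where $A$ is measurable with ellipticity constant $\lambda$. There are $\gamma>0$ and $C$, depending only on $n$ and $\lambda$, such that
\[ \norm{H}_{C^{\gamma,\gamma/2}(Q_{1/4})}\le C\left(\norm{H}_{L^1(Q_{1/2})}+\norm{g}_{L^\infty(Q_{1/2})}\right). \]
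\end{thm}

The estimate is often stated with the $L^2$ norm of $H$. The version above follows by the usual interpolation and absorption argument.

In an open set where $u$ is bounded, we can choose $\xi$ in \eqref{e:renormalized} equal to $u_i$ near the range of $u$. Then $u_i$ is a weak solution of a linear equation with bounded right hand side. By Theorem \ref{t:dgnm} and reflection, it is locally H\"older continuous up to $\partial\Omega$. If $\Omega$ and $R$ are smooth and $A_i=d_i\,\mathrm{Id}$, the Schauder estimates for the Neumann problem then show that $u$ is $C^\infty$. So our task is to prove boundedness.

\section{Proofs}
We first show that the oscillation improves from one scale to the next. The following lemma does not require the oscillation to be small.

\begin{lemma}\label{l:improvement}
Given $M,\Lambda\ge1$, there is $C_0=C_0(M,\Lambda)\ge1$ with the following property. For every $\vartheta\in(0,1/2]$ there are $\rho\in(0,1/4)$ and $\kappa_0>0$, depending on $M$, $\Lambda$ and $\vartheta$, such that if $u$ is a $\kappa$-solution in $Q_1$ and
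\[ a\in[0,M]^m,\qquad 0<\omega\le\Lambda,\qquad E(u,a;Q_1)\le\omega^2,\qquad\kappa\le\kappa_0\omega^2, \]
then there is $a'\in[0,\infty)^m$ with
\[ |a'-a|\le C_0\omega,\qquad E(u,a';Q_\rho)\le\vartheta^2\omega^2. \]
\end{lemma}

\begin{proof}
We use a small parameter $\tau\in(0,1)$. In this proof, $C$ may depend on $M$ and $\Lambda$, but not on $\tau$, $\rho$, $\vartheta$ or $\omega$. We will take $\kappa_0\le1$, so Proposition \ref{p:energy} gives
\begin{equation}\label{e:vbounds}
\norm{\grad v}_{L^2(Q_{3/4})}+\norm{v}_{L^{p_*}(Q_{3/4})}\le C\omega.
\end{equation}

We begin by finding a truncation of $u_i$ that almost solves the linear equation. Since $p>2$, there is $N_0=N_0(M,\tau)\ge1$ such that
\begin{equation}\label{e:N0}
|u|\le\tau|v|^p\qquad\text{wherever }|u|>N_0.
\end{equation}
Since $\int^\infty\dd s/(1+s)$ diverges, there are $N_1>N_0$ and a smooth function $\Theta$ with $\Theta(s)=s$ in $[0,N_0]$ and
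\[ 0\le\Theta'\le1,\qquad \Theta'=0\text{ in }[N_1,\infty),\qquad|\Theta''(s)|\le\frac{\tau}{1+s}. \]
Let $N=(N_1/\tau)^2$. Fix a smooth function $\zeta$, with values in $[0,1]$, equal to $1$ in $[0,1]$ and to $0$ in $[2,\infty)$. For a given index $i$ we put
\[ \xi(u)=\Theta(u_i)\,\zeta(|u|/N),\qquad f=\xi(u). \]
Then $0\le f\le u_i$, and $f=u_i$ where $|u|\le N_0$. By \eqref{e:N0},
\begin{equation}\label{e:fu}
\norm{u_i-f}_{L^1(Q_1)}\le C\tau\omega^2\le C\tau\omega.
\end{equation}
Equation \eqref{e:renormalized} says that $\partial_tf-\dv(A_i\grad f)=\dv F+g$, where
\begin{align*}
F&=\sum_{j\ne i}\partial_j\xi(u)(A_j-A_i)\grad u_j,\\
g&=\kappa D\xi(u)\cdot R(u)-\sum_{j,l}\partial_{jl}\xi(u)A_j\grad u_j\cdot\grad u_l.
\end{align*}
We have $|\grad u_j|=2\sqrt{1+u_j}\,|\grad v_j|$ and $\Theta\le N_1$. Also $|u|\le2N$ in the support of $\xi$, and $u_i\le N_1$ where $\Theta'(u_i)\neq0$. Therefore
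\begin{align*}
|F|&\le CN_1N^{-1/2}|\grad v|= C\tau|\grad v|,\\
|g|&\le C_\tau\kappa+C\left(\tau+\sqrt{N_1/N}+N_1/N\right)|\grad v|^2\le C_\tau\kappa+C\tau|\grad v|^2,
\end{align*}
where $C_\tau\ge1$ is a bound for $|D\xi\cdot R|$, valid for all $i$. We choose $\kappa_0=\tau/C_\tau$. By \eqref{e:vbounds},
\begin{equation}\label{e:Fg}
\norm{F}_{L^2(Q_{3/4})}+\norm{g}_{L^1(Q_{3/4})}\le C\tau\omega.
\end{equation}

Next we compare $f$ with an exact solution. Let $\varphi$ be a smooth cutoff function which equals $1$ in $Q_{1/2}$ and vanishes near the parabolic boundary of $Q_{3/4}$. Write $\mathcal L=\partial_t-\dv(A_i\grad\,\cdot\,)$. Let $H_i$ and $e_1$ be the energy solutions in $Q_{3/4}$, with zero initial and boundary values, of
\begin{align*}
\mathcal LH_i&=(f-a_i)\partial_t\varphi-A_i\grad f\cdot\grad\varphi-\dv\big((f-a_i)A_i\grad\varphi\big),\\
\mathcal Le_1&=\dv(\varphi F)-F\cdot\grad\varphi.
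\end{align*}
They exist because $f\in L^2_tH^1_x$. We have $\mathcal LH_i=0$ in $Q_{1/2}$, and $\norm{e_1}_{L^2}\le C\norm{F}_{L^2}$.

The remainder $e_2=\varphi(f-a_i)-H_i-e_1$ belongs to $L^2_tH^1_0(B_{3/4})$ and solves $\mathcal Le_2=\varphi g$ with zero initial value. Hence $\norm{e_2(\cdot,t)}_{L^1}\le\norm{\varphi g}_{L^1}$ for almost every $t$. This is the usual $L^1$ estimate, obtained by mollifying in time and testing with increasing Lipschitz approximations of the sign of $e_2$. We do this for every $i$ and write $H=(H_1,\dots,H_m)$. From \eqref{e:fu} and \eqref{e:Fg},
\begin{equation}\label{e:comparison}
\norm{u-a-H}_{L^1(Q_{1/2})}\le C\tau\omega.
\end{equation}

Since $|u-a|\le C(|v|+|v|^2)$, it follows that $\norm{H}_{L^1(Q_{1/2})}\le C\omega$. Theorem \ref{t:dgnm} gives a constant $C_0(M,\Lambda)\ge1$ such that, for all $\rho<1/4$,
\[ |H(0,0)|\le C_0\omega,\qquad |H-H(0,0)|\le C_0\rho^\gamma\omega\quad\text{in }Q_\rho. \]
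We define $a_i'=(a_i+H_i(0,0))_+$, so that $|a'-a|\le C_0\omega$. Let $v_i'=\sqrt{1+u_i}-\sqrt{1+a_i'}$. Because $u_i\ge0$,
\[ |v'|\le|u-a'|\le|u-a-H(0,0)|\le|u-a-H|+C_0\rho^\gamma\omega\quad\text{in }Q_\rho. \]
We also have $|v'|\le|v|+C_0\omega$. By \eqref{e:comparison} and \eqref{e:vbounds}, the function $Y=(|v'|-C_0\rho^\gamma\omega)_+$ satisfies
\[ \norm{Y}_{L^1(Q_\rho)}\le C\tau\omega,\qquad\norm{Y}_{L^{p_*}(Q_\rho)}\le C\omega. \]
Since $p<p_*$, interpolation gives $\norm{Y}_{L^p(Q_\rho)}\le C\tau^b\omega$ for some $b=b(n,p)>0$. Thus
\[ \left(\avg{Q_\rho}|v'|^p\right)^{1/p}\le \delta\omega,\qquad\text{where }\delta=C\left(\rho^\gamma+\rho^{-(n+2)/p}\tau^b\right). \]
If $\delta\le1$, we get $E(u,a';Q_\rho)\le(1+\Lambda^{p-2})\delta^2\omega^2$. We choose first $\rho$ and then $\tau$ so small that this is at most $\vartheta^2\omega^2$. This choice also fixes $\kappa_0$.
\end{proof}

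Iterating the lemma, we obtain a criterion for boundedness that involves a single scale.

\begin{prop}\label{p:criterion}
For every $q\in(1,1+2/n)$ and $K>0$ there are $r_0>0$ and $M$ such that the following holds. If $u$ is a $1$-solution in $Q_r(x_0,t_0)$ for some $r\le r_0$, and
\[ \frac1{|Q_r|}\int_{Q_r(x_0,t_0)}|u|^q\le K, \]
then $|u|\le M$ almost everywhere in $Q_{r/2}(x_0,t_0)$.
\end{prop}

\begin{proof}
Take $z\in Q_{r/2}(x_0,t_0)$ and rescale $Q_{r/2}(z)$ to $Q_1$. We obtain a $\kappa$-solution, still called $u$, with $\kappa\le r_0^2$. Since $\sqrt{1+u_i}-1\le\sqrt{u_i}$, it satisfies $E(u,0;Q_1)\le\Lambda^2$ for some $\Lambda=\Lambda(K)\ge1$. We set
\[ M=C_0(1,\Lambda)\Lambda+1,\qquad\omega_k=\frac{2^{-k}}{C_0(M,1)}\quad(k\ge1). \]
We will find $a^k\in[0,\infty)^m$ and radii $r_k\le4^{-k}$ such that
\begin{equation}\label{e:induction}
|a^k|\le M-2^{1-k},\qquad E(u,a^k;Q_{r_k})\le\omega_k^2.
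\end{equation}

\noindent\textbf{Step 1.}
We apply Lemma \ref{l:improvement} with the parameters $(1,\Lambda,\omega_1/\Lambda)$ in place of $(M,\Lambda,\vartheta)$, and with $a=0$ and $\omega=\Lambda$. This is allowed if
\begin{equation}\label{e:r01}
r_0^2\le\kappa_0(1,\Lambda,\omega_1/\Lambda).
\end{equation}
We get $a^1$ and $r_1$ satisfying \eqref{e:induction}.

\noindent\textbf{Step $k+1$.}
Assume \eqref{e:induction}. Rescaling $Q_{r_k}$ to $Q_1$ gives an $r_k^2\kappa$-solution. We apply Lemma \ref{l:improvement} to it with the parameters $(M,1,1/2)$, and with $a=a^k$ and $\omega=\omega_k$. Since $r_k^2\le4^{-k}$, this is allowed for every $k$ if
\begin{equation}\label{e:r02}
r_0^2\le\frac{\kappa_0(M,1,1/2)}{C_0(M,1)^2}.
\end{equation}
We get $r_{k+1}=\rho r_k$ and a point $a^{k+1}$ with $|a^{k+1}-a^k|\le2^{-k}$ and $E(u,a^{k+1};Q_{r_{k+1}})\le\omega_{k+1}^2$. This is \eqref{e:induction} for $k+1$.

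The constants are chosen in the order $\Lambda$, $M$, $\omega_1$, $r_0$. This is possible because $C_0$ does not depend on $\vartheta$. The only conditions on $r_0$ are \eqref{e:r01} and \eqref{e:r02}.

The sequence $a^k$ converges and $\omega_k\to0$. So if $z$ is a Lebesgue point of the functions $\sqrt{1+u_i}$ with respect to parabolic cylinders, the value of $u$ at $z$ is $\lim a^k$, which has norm at most $M$. Almost every $z$ is such a point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Take $q=1+1/n$. By Theorem \ref{t:entropy}, the functions $\sqrt{u_i}(\cdot,t)$ are bounded in $L^2(\Omega)$, and therefore their averages are bounded too. By \eqref{e:gn}, for every measurable $B\subset\Omega$ and almost every $t$,
\[ \int_B|u(\cdot,t)|^q\le C_1|B|+C_1\int_\Omega I(\cdot,t), \]
where $C_1$ depends on the solution only through $\int_\Omega h(u_0)$. Let $x_0\in\overline\Omega$, $r\le r_\Omega$ and $t_0>r^2$. After reflection if necessary, we get
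\begin{equation}\label{e:late}
\frac1{|Q_r|}\int_{Q_r(x_0,t_0)}|u|^q\le 2C_1+\frac{2C_1}{|Q_r|}\int_{t_0-r^2}^\infty\int_\Omega I.
\end{equation}
Let $r_0$ and $M$ be given by Proposition \ref{p:criterion} for $K=2C_1+1$, and fix $r=\min(r_0,r_\Omega)$. Since $I$ is integrable in $\Omega\times(0,\infty)$, there is a time $T_1$ such that the last term in \eqref{e:late} is at most $1$ for all $t_0\ge T_1$. Hence $|u|\le M$ almost everywhere in $\Omega\times(T_1,\infty)$.

As explained after Theorem \ref{t:dgnm}, the H\"older estimate and the smoothness follow, with $T_0=T_1+1$. Finally, by the Poincar\'e inequality, the difference between $\sqrt{u_i}$ and its spatial average tends to zero in $L^2(\Omega\times(t,t+1))$ as $t\to\infty$. This difference is uniformly continuous for $t\ge T_0$, so it tends to zero uniformly.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:partial}]
Fix $\eps\in(0,1)$. Let $Z$ be the set of points $(x_0,t_0)\in\overline\Omega\times(0,\infty)$ where
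\[ \limsup_{r\to0}\ r^{-n-\eps}\int_{t_0-r^2}^{t_0+r^2}\int_{\Omega\cap B_r(x_0)}I>1. \]
Since $I$ is integrable, Vitali's covering lemma shows that $Z$ has finite parabolic Hausdorff measure of dimension $n+\eps$. It is enough to prove that $\Sigma\subset Z$.

Take a point outside $Z$. After a reflection and a translation, we can assume that it is the origin, that $u$ is a $1$-solution near it, and that
\begin{equation}\label{e:density}
\int_{-r^2}^{r^2}\int_{B_r}I\le Cr^{n+\eps}\qquad\text{for }r\le r_1,
\end{equation}
with $r_1<1$ small. From now on the constants may depend on the solution and on the point, but not on $r$.

We first bound the averages of the function $V(u)$ from Proposition \ref{p:log}. Let $\varphi\in C_c^\infty(B_1)$ be nonnegative with integral one, and put
\[ V_r(t)=\int r^{-n}\varphi(x/r)V(u(x,t))\dd x,\qquad S(r)=\esssup_{|t|<r^2/2}V_r(t). \]
By \eqref{e:density} and the Cauchy--Schwarz inequality, $\int_{-r^2}^{r^2}\int_{B_r}\sqrt I\le Cr^{n+1+\eps/2}$. So Proposition \ref{p:log} and the Poincar\'e inequality give
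\begin{gather*}
V_r(t)\le V_r(s)+Cr^{\eps/2}\qquad\text{for almost all }-r^2<s<t<r^2,\\
\frac1{r^2}\int_{-r^2}^{r^2}|V_{r/2}(s)-V_r(s)|\dd s\le Cr^{\eps/2}.
\end{gather*}
We use the first inequality with $r/2$ in place of $r$, average it over $s\in(-r^2/4,-r^2/8)$, and then use the second one. The result is
\[ S(r/2)\le S(r)+Cr^{\eps/2}. \]
Since $S(r_1)$ is finite, $S(r)$ is bounded along the sequence $r=2^{-k}r_1$. We only consider these radii below.

By Chebyshev's inequality, for almost every $|t|<r^2/2$ we have $|u(\cdot,t)|\le C$ in a subset of $B_r$ of measure at least $c|B_r|$. Let $\ell_i(t)$ be the average of $\sqrt{u_i}(\cdot,t)$ in $B_r$, and let $D(t)=r^{2-n}\int_{B_r}I(\cdot,t)$. The Poincar\'e inequality gives $\ell_i\le C+C\sqrt D$. The bound on the total mass gives $\ell_i\le Cr^{-n/2}$.

We choose $q=1+\eps/n$, so that $n(p-2)/2=\eps$. The two bounds for $\ell_i$ imply $\ell_i^p\le C+Cr^{-\eps}D$. Adding \eqref{e:gn}, scaled to $B_r$, we obtain
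\[ \avg{B_r}|u(\cdot,t)|^q\le C+Cr^{-\eps}D(t)\qquad\text{for almost every }|t|<r^2/2. \]
By \eqref{e:density}, the average of $D$ in time is at most $Cr^\eps$. Hence the average of $|u|^q$ in $Q_{r/2}(0,r^2/32)$ is bounded by a constant $K$ independent of $r$. For $r$ small, Proposition \ref{p:criterion} shows that $u$ is bounded in $Q_{r/4}(0,r^2/32)$, which is a neighborhood of the origin.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:example}]
We construct the solution first and the nonlinearity afterwards. We take $\mu_i=0$. All functions depend only on $x=x_1$ and $s=1-t$. Choose $\alpha$ and $\beta$ with $\max(0,1-\eps)<\beta<2\alpha<1$. For $B\ge1$ let
\[ \Phi_B=(s+Bx^2)^{-\alpha},\qquad\Psi_B=\frac{2B\left(s+(1-2\alpha)Bx^2\right)}{(s+Bx^2)^{\alpha+1}}. \]
Differentiating, we find
\[ \partial_s\Psi_B=\partial_x^2\Phi_B=\frac{2\alpha B\left((1+2\alpha)Bx^2-s\right)}{(s+Bx^2)^{\alpha+2}}. \]
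Fix $B$ with $(1-2\alpha)B^{1-\alpha}\ge4$, and put
\[ P=\Phi_1-\tfrac12\Phi_B,\qquad W=\tfrac12\Psi_B-\Psi_1-\Phi_1. \]
For $s\ge0$ we have $4\Phi_1\le\frac12\Psi_B\le B\Phi_1$ and $0\le\Psi_1\le2\Phi_1$. Therefore
\[ \tfrac12\Phi_1\le P\le\Phi_1,\qquad\Phi_1\le W\le B\Phi_1,\qquad\partial_tW-\partial_x^2P=-\alpha(s+x^2)^{-\alpha-1}. \]
Let $d_1=1/(4B)$, $d_2=2$, $d_3=d_4=1$ and $\mathcal L_i=\partial_t-d_i\partial_x^2$. The functions $U_1=d_2W-P$ and $U_2=P-d_1W$ are positive and comparable to $\Phi_1$. They satisfy
\begin{equation}\label{e:block}
\begin{gathered}
\mathcal L_1U_1+\mathcal L_2U_2=-(d_2-d_1)\alpha(s+x^2)^{-\alpha-1},\\
|\mathcal L_2U_2|\le C(s+x^2)^{-\alpha-1},
\end{gathered}
\end{equation}
where the second line follows from homogeneity.

Let $\mathcal C\subset[-1/4,1/4]$ be a self-similar Cantor set of dimension $\beta$. Its natural probability measure $\sigma$ satisfies $\sigma(B_r(x_0))\ge cr^\beta$ for $x_0\in\mathcal C$ and $r\le1$. Put $Y_i=c_0\,\sigma*U_i$, where the convolution is in $x$ and $c_0$ is a large constant. These functions are smooth in the open set $\{s>-\dist(x,\mathcal C)^2\}$, which contains
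\[ \mathcal D=\{(x,t)\in[-1,1]\times[0,1]\}\setminus(\mathcal C\times\{1\}). \]
At parabolic distance $r$ from a point of $\mathcal C\times\{1\}$ we have $Y_i\ge cr^{\beta-2\alpha}$, which tends to infinity as $r\to0$. In $\mathcal D$ we have $Y_1\ge c_0/3$, and $|\log(Y_2/Y_1)|$ is bounded independently of $c_0$. By \eqref{e:block}, if $c_0$ is large,
\[ \sum_{i=1}^2(\mathcal L_iY_i)\log Y_i=(\mathcal L_1Y_1+\mathcal L_2Y_2)\log Y_1+(\mathcal L_2Y_2)\log\frac{Y_2}{Y_1}\le0\quad\text{in }\mathcal D. \]

Let $\psi(x)$ be a smooth cutoff function, with values in $[0,1]$, equal to $1$ for $|x|\le1/2$ and to $0$ for $|x|\ge3/4$. We define
\[ u_i=\psi Y_i+1-\psi\ \ (i=1,2),\qquad u_3=2+c_1s,\qquad u_4=2+\sin(\pi x/2). \]
These functions are positive and satisfy the Neumann condition. Let $f_i=\mathcal L_iu_i$. The sum of $f_i\log u_i$ over $i=1,2,4$ is bounded above in $\mathcal D$, while $f_3\log u_3\le-c_1\log2$. So for $c_1$ large,
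\begin{equation}\label{e:strict}
\sum_{i=1}^4f_i\log u_i<0\qquad\text{in }\mathcal D.
\end{equation}

The pair $(u_3,u_4)$ determines $(x,t)$, smoothly if $|x|<1$. Near $x=\pm1$ we have $f_1=f_2=0$, and everywhere $f_3=-c_1$ and $f_4=\frac{\pi^2}4(u_4-2)$. Hence $f=F(u_3,u_4)$, where $F$ is smooth in an open set $O\subset\R^2$ that contains $(u_3,u_4)(\mathcal D)$. The set $u(\mathcal D)$ is closed in $\R^4$, because $u_1\to\infty$ at $\mathcal C\times\{1\}$. By \eqref{e:strict}, it is contained in the open set
\[ \mathcal U=\Big\{y\in(0,\infty)^4:(y_3,y_4)\in O,\ \sum_iF_i(y_3,y_4)\log y_i<0\Big\}. \]
Take $\chi\in C^\infty(\R^4;[0,1])$, equal to $1$ on $u(\mathcal D)$ and with support in $\mathcal U$. Then $R(y)=\chi(y)F(y_3,y_4)$, extended by zero, is smooth and satisfies \eqref{e:entropycondition}. The function $u$ solves \eqref{e:equation} classically for $0\le t<1$.

For every $T<1$, $u$ is Lipschitz in $\overline\Omega\times[0,T]$ and its components are bounded below by a positive constant. The weak-strong uniqueness theorem of \cite{F17} says that in this situation every renormalized solution with the same initial data equals $u$ for $t<1$. Its singular set therefore contains $\mathcal C\times[-1,1]^{n-1}\times\{1\}$, which has dimension $n-1+\beta>n-\eps$.
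\end{proof}

\section*{Appendix}
\setcounter{equation}{0}
\setcounter{thm}{0}
\renewcommand{\theequation}{A.\arabic{equation}}
\renewcommand{\thethm}{A.\arabic{thm}}

Here we construct the recentered entropies, and use them to prove the inequalities stated in Section 2. The construction is a variant of the one in \cite{F17}. We shift the relative entropy by one, so that the constants do not degenerate when some $a_i$ vanishes.

\begin{lemma}[Recentered entropy]\label{l:eta}
For every $a\in[0,M]^m$ there is a continuous function $\eta:[0,\infty)^m\to[0,\infty)$, smooth in $(0,\infty)^m$, and there are weights $w_i(u)$ with $\frac1{1+u_i}\le w_i\le\frac1{u_i}$, such that for all $u\in(0,\infty)^m$ and $y_1,\dots,y_m\in\R^n$,
\begin{gather}
c|v|^2\le\eta,\qquad\eta\log(2+\eta)\le C\left(|v|^2+|v|^p\right),\label{e:eta1}\\
c\sum_iw_i|y_i|^2\le\sum_{i,j}\partial_{ij}\eta\,A_iy_i\cdot y_j\le C\sum_iw_i|y_i|^2,\label{e:eta2}\\
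\sum_i\frac{|\partial_i\eta|^2}{w_i}\le C\eta\log(2+\eta),\label{e:eta3}\\
D\eta\cdot R\le C.\label{e:eta4}
\end{gather}
The constants $c,C>0$ depend on $a$ only through $M$.
\end{lemma}

\begin{proof}
Let $\phi(s)=s\log s-s+1$ and
\[ G(u)=\sum_i(1+a_i)\,\phi\Big(\frac{1+u_i}{1+a_i}\Big),\qquad\ell=h-G. \]
Then $\partial_{ij}G=\delta_{ij}/(1+u_i)$, and
\[ \partial_i\ell=\mu_i+\log(1+a_i)-\log\Big(1+\frac1{u_i}\Big),\qquad\partial_{ij}\ell=\frac{\delta_{ij}}{u_i(1+u_i)}. \]
In particular $|\ell|\le C(1+|u|)$. Let $\chi_0$ be the square of a smooth function that has values in $[0,1]$, vanishes in $(-\infty,1]$ and equals $1$ in $[2,\infty)$. For $L\ge1$, put $\chi(u)=\chi_0(L^{-1}\log(1+|u|))$. Then
\[ |\partial_i\chi|\le\frac{C\sqrt\chi}{L(1+|u|)},\qquad|\partial_{ij}\chi|\le\frac C{L(1+|u|)^2}. \]
We define
\[ \eta=G+\chi\ell=(1-\chi)G+\chi h,\qquad w_i=\frac1{1+u_i}+\frac{\chi}{u_i(1+u_i)}. \]

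Since $\log(1+1/s)\le(s(1+s))^{-1/2}$ and $w_i(1+|u|)\ge1$, we have
\begin{equation}\label{e:dl}
\sqrt\chi\,|\partial_i\ell|\le\sqrt{w_i}+C\le C\sqrt{w_i(1+|u|)}.
\end{equation}
Consequently
\[ |\partial_{ij}\eta-w_i\delta_{ij}|=|\partial_i\chi\,\partial_j\ell+\partial_j\chi\,\partial_i\ell+\ell\,\partial_{ij}\chi|\le\frac CL\sqrt{w_iw_j}, \]
with $C$ independent of $L$. This gives \eqref{e:eta2} if $L$ is large. The function $G$ is superlinear, uniformly in $a\in[0,M]^m$. So we can fix $L=L(M)$ so large that also
\begin{equation}\label{e:support}
G\ge2|\ell|+1+|u|\qquad\text{in the support of }\chi.
\end{equation}
Then $G/2\le\eta\le2G$ everywhere.

For $s\ge0$ we have the elementary inequalities
\begin{gather*}
(\sqrt s-1)^2\le\phi(s),\qquad s\log^2s\le C\phi(s)\log(2+\phi(s)),\\
\phi(s)\log(2+\phi(s))\le C\left(|\sqrt s-1|^2+|\sqrt s-1|^p\right).
\end{gather*}
They give \eqref{e:eta1}, and also $|\partial_iG|^2/w_i\le(1+u_i)|\partial_iG|^2\le CG\log(2+G)$. The remaining part of $\partial_i\eta$ is $\chi\partial_i\ell+\ell\partial_i\chi$, which vanishes outside the support of $\chi$. By \eqref{e:dl} and \eqref{e:support}, its square is at most $Cw_iG$. This proves \eqref{e:eta3}.

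Finally, $D\eta=\chi Dh+(1-\chi)DG+\ell D\chi$. We have $\chi Dh\cdot R\le0$ by \eqref{e:entropycondition}. The other two terms are bounded and vanish for $|u|\ge e^{2L}$. This proves \eqref{e:eta4}.
\end{proof}

The function $\eta$ is not admissible in \eqref{e:renormalized}, so we need an approximation. Given a $\kappa$-solution $u$, we write $\eta$ for $\eta(u)$ and put
\[ J=\sum_i\partial_i\eta\,A_i\grad u_i,\qquad X=\sum_i\partial_i\eta\,\grad u_i,\qquad\mathcal Q=\sum_{i,j}\partial_{ij}\eta\,A_i\grad u_i\cdot\grad u_j. \]
A term that contains $\grad u_i$ is understood to be zero where $u_i=0$. By \eqref{e:eta2} and \eqref{e:eta3},
\begin{equation}\label{e:JQ}
c|\grad v|^2\le\mathcal Q\le CI,\qquad|J|^2+|X|^2\le C\mathcal Q\,\eta\log(2+\eta).
\end{equation}
The function $\eta\log(2+\eta)$ is integrable by \eqref{e:eta1} and \eqref{e:gn}. Hence $J$ and $X$ are integrable too.

\begin{lemma}\label{l:chain}
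Let $\theta(s)=s$ or $\theta(s)=\log(1+s)$. Then $\grad(\theta(\eta))=\theta'(\eta)X$, and
\begin{equation}\label{e:chain}
\partial_t\theta(\eta)-\dv(\theta'(\eta)J)+\theta'(\eta)\mathcal Q+\theta''(\eta)J\cdot X\le C\kappa
\end{equation}
in the sense of distributions.
\end{lemma}

\begin{proof}
With $\zeta$ as in the proof of Lemma \ref{l:improvement}, define $\theta_N$ by
\[ \theta_N(0)=0,\qquad\theta_N'(s)=\theta'(s)\,\zeta\big(N^{-1}\log(2+s)\big). \]
Then $\theta_N'$ has compact support and, uniformly in $N\ge1$,
\begin{equation}\label{e:thetaN}
0\le\theta_N'\le1,\qquad|\theta_N''(s)|\le\frac C{(2+s)\log(2+s)}.
\end{equation}
For small $\delta>0$ let $u^\delta=u+(\delta,\dots,\delta)$. The function $\xi(u)=\theta_N(\eta(u^\delta))$ is admissible in \eqref{e:renormalized}. Since $R$ is locally Lipschitz, \eqref{e:eta4} at the point $u^\delta$ gives
\[ D\xi(u)\cdot R(u)\le C+C_N\delta|\log\delta|. \]
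The left hand side of \eqref{e:renormalized} is that of \eqref{e:chain}, with $\theta_N$ and $u^\delta$ in place of $\theta$ and $u$. The upper bounds in \eqref{e:JQ} hold for $u^\delta$ with the same $I$, because $w_i(u^\delta)\le1/u_i$. All the terms converge almost everywhere as $\delta\to0$, by the formula for $\eta$. So dominated convergence gives both assertions for $\theta_N$.

Now let $N\to\infty$. By \eqref{e:JQ} and \eqref{e:thetaN}, we have $|\theta_N''(\eta)J\cdot X|\le CI$. The other terms are dominated by $\eta$, $|J|$, $|X|$ and $\mathcal Q$. We conclude by dominated convergence again.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:energy}]
Take $\theta(s)=s$ in \eqref{e:chain}. Let $\varphi$ be a cutoff function which equals $1$ in $Q_{3/4}$ and vanishes near the parabolic boundary of $Q_1$. Testing with $\varphi^2$, we get for almost every $t\in(-1,0)$
\[ \int_{B_1}\varphi^2\eta(\cdot,t)+\int_{-1}^t\int_{B_1}\varphi^2\mathcal Q\le C\kappa+\int_{-1}^t\int_{B_1}\left(\eta\,|\partial_t\varphi^2|+2\varphi|J||\grad\varphi|\right). \]
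By \eqref{e:JQ}, $2\varphi|J||\grad\varphi|\le\frac12\varphi^2\mathcal Q+C\eta\log(2+\eta)$. We absorb the first term and use \eqref{e:eta1} to obtain
\[ \esssup_{-9/16<t<0}\int_{B_{3/4}}|v(\cdot,t)|^2+\int_{Q_{3/4}}|\grad v|^2\le C\left(E(u,a;Q_1)+\kappa\right). \]
The bound in $L^{p_*}$ follows from \eqref{e:gn}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:log}]
Take $a=0$, $\theta(s)=\log(1+s)$, $V=\theta(\eta)$ and $F=J/(1+\eta)$. The growth properties of $V$ follow from \eqref{e:eta1}. By \eqref{e:JQ}, we have $|J|+|X|\le C(1+\eta)\sqrt I$. This bounds $F$, $\grad(V(u))$ and $\theta''(\eta)J\cdot X$ as required. The result is \eqref{e:chain} after dropping the nonnegative term $\theta'(\eta)\mathcal Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:entropy}]
We repeat the proof of Lemma \ref{l:chain} in $\Omega\times[0,\infty)$, with $\theta(s)=s$, $\eta=h$, $w_i=1/u_i$, and test functions that depend only on $t$. In this case
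\[ 4\lambda I\le\mathcal Q\le CI,\qquad|J\cdot X|\le CI\,(2+h)\log(2+h),\qquad Dh\cdot R\le0. \]
So we can pass to the same limits, now with zero on the right hand side and no flux term. The initial term is $\int_\Omega\theta_N(h(u_0))\le\int_\Omega h(u_0)$, and the inequality follows.
\end{proof}

\end{document}
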